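\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Oo}{{\cal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ql}{{\mathbb Q}_\ell}
\newcommand{\dd}{{\bf d}}
\newcommand{\sss}{{\bf s}}

\begin{document}

\centerline{\Large\bf Hilbert Schemes of Points on Arithmetic Surfaces}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and $W$ its ring of Witt vectors. Let $X$ be an {\it arithmetic surface}, i.e. a connected regular scheme of dimension two, projective and flat over $W$. Grothendieck's theory puts no geometric structure on the set of length $n$ subschemes of $X$. They are not flat over $W$, and many of them, such as $Spec\,W[T]/(p^n,T)\subset\PP^1_W$, are not subschemes of the special fiber either.

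For a smooth complex surface $S$ the corresponding set is described by three classical theorems. Brian\c con [Br] proved that the subschemes supported at a given point form an irreducible variety of dimension $n-1$. G\"ottsche [G\"o] found the Poincar\'e polynomials
$$
\sum_{n\ge0}q^nP_t(Hilb^n(S))=\prod_{m\ge1}\prod_i\big(1-(-t)^it^{2m-2}q^m\big)^{(-1)^{i+1}b_i(S)},
$$
and with Soergel [GS] he lifted this identity to sheaves. Finally, Nakajima [Na] and Grojnowski [Gr] made the oscillator algebra act by correspondences. All three results have higher rank versions. The first is due to Baranovsky [Ba] and Ellingsrud--Lehn [EL], the second (for Quot schemes) to Jindal, Kaushik, Monavari, Ricolfi and Schlegel Mejia [J+], and the third (for moduli of stable sheaves) to Baranovsky [Ba]. Brian\c con's theorem also holds over fields of any characteristic (cf. [Pr]).

In mixed characteristic a numerical trace of this picture has been known since 1955. Lustig [Lu] showed that in any two-dimensional regular local ring whose residue field has $c$ elements, the ideals of finite colength are counted by $\prod_m(1-c^{m-1}q^m)^{-1}$ (see also [Se], [Ly], [CL]). This raises the problem of finding the spaces behind these numbers and deciding whether the three theorems hold for them. We have not seen it recorded as a formal conjecture, and we know of no results on it beyond the counting formulas, even for the ring $W[[T]]$. The closest geometric work deals with lattices over $W$: the Witt vector affine Grassmannian of Zhu [Zh] and Bhatt--Scholze [BS], and its Springer theory (cf. [Ch], [NV]).

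\bigskip

We solve this problem for every $X$ and in every rank. Let $C$ be the reduced special fiber of $X$, which may be arbitrarily singular, and let $E$ be a vector bundle of rank $r\ge1$ on $X$.

(a) The length $n$ quotients of $E$ are parametrized by the perfection $Q_n$ of a projective variety over $k$ (Theorem 1.3).

(b) The quotients supported at a given point form an irreducible variety of dimension $rn-1$ (Theorem 2.2). This covers all two-dimensional regular local rings with residue field $k$, including the ramified ones.

(c) The Betti numbers of $Q_n$ are given by an infinite product, which for $r=1$ is G\"ottsche's product with the \'etale Betti numbers of $X$. It comes from a decomposition of sheaves (Theorem 3.3, Corollary 3.4).

(d) The oscillator algebra of the lattice of vertical divisors of $X$ acts on the span of the irreducible components of all $Q_n$, and this span is its Fock space (Theorem 4.1). We do not construct operators for classes other than divisors.

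\bigskip

The usual proofs rely on a smooth ambient space, a torus action or pairs of commuting matrices. None of these is available here. To prove (b) we use the correspondence of [EL] to bound the dimension of a component from below. This leaves two series of possible extra components, and Zariski's connectedness theorem rules them out. For (c) and (d) we use virtual classes on the spaces of flags introduced by Negu\c t [Ne], and we detect cycles by their tautological numbers (cf. [EGL], [MMSV] for such computations over a field). A quotient of $E$ is not a vector space, so there is no tautological bundle. We show in Section 5 that its Chern numbers exist nevertheless.

\tableofcontents

\section{Perfect Quot schemes.}

A {\it perfect variety} is the perfection of a separated $k$-scheme of finite type, called a {\it model}. It is projective if it has a projective model. Unless we say otherwise, $C$, $\A^n$, etc. stand for the perfections of these varieties. We use the following facts (cf. [BS, \S3], [Zh, Appendix A]). Perfection changes neither the topological space nor the \'etale cohomology. Morphisms and perfect complexes descend to suitable models. A separated quasi-compact perfect scheme which is locally a perfect variety is a perfect variety.

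Direct images identify the rational Chow groups of all models of a perfect variety $S$. We denote them by $A_*(S)$; Chern classes, proper direct images and degrees make sense on them. Cohomology has coefficients in $\Ql$, $\ell\ne p$, and Tate twists are omitted.

\bigskip

{\bf Definition.} Let $A$ be a perfect $k$-algebra and $M$ a finitely generated $W(A)$-module killed by a power of $p$. For $s\in Spec\,A$ put $M_s=M\otimes W(\kappa(s))$. We call $M$ a {\it family of length $n$} if every $M_s$ has length $n$.

\begin{lemma}
(a) For any $M$ as above, the length of $M_s$ is upper semicontinuous.

(b) A family of length $n$ is, locally on $Spec\,A$, the cokernel of a square matrix whose determinant is a unit times $p^n$. Hence it is perfect over $W(A)$, and its derived and ordinary base changes along maps of perfect algebras agree.

(c) The vanishing of an element of a family is a closed condition on the base.

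(d) Extensions of families and kernels of surjections of families are families, and their formation commutes with base change.
\end{lemma}
{\it Proof.} Write $M=W(A)^g/K$ and fix $s$. Choose $g$ elements of $K$ which generate the kernel of $W(\kappa(s))^g\to M_s$, and let $\phi$ be the matrix they form. At every point the length of the fiber of $M$ is at most the valuation of $\det\phi$, with equality at $s$. This gives (a).

Let $M$ be a family. Since $A$ is reduced, an element of $W(A)$ which is divisible by $p^n$ at every point is divisible by $p^n$. Thus $\det\phi=p^nw$, and after shrinking the base $w$ is a unit. For $v\in K$ the vector $adj(\phi)v$ is divisible by $p^n$ at every point, so $v$ lies in the image of $\phi$. This proves (b). The class of a vector $v$ vanishes exactly when $adj(\phi)v\equiv0\bmod p^n$, whence (c). Part (d) follows from (b). $\Box$

\bigskip

In particular, a family killed by $p$ is a vector bundle on $Spec\,A$.

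For a perfect $k$-scheme $S$ let $X_S=X\times_WW(S)$, viewed as a $p$-adic formal scheme. (The completion has no effect on modules killed by a power of $p$, or on their Tor groups.) A sheaf on $X_S$ is a family of length $n$ if, locally on $S$, it comes from a $B\otimes_WW(A)$-module which is such a family over $W(A)$, where $Spec\,B\subset X$ is an affine open subset. Its support is then finite over $S$. Put
$$
Q_n(S)=\{N\subset E_S\ |\ E_S/N\mbox{ is a family of length }n\}.
$$

Given $x:S\to C$, we also write $x$ for its graph $S\to X_S$, and put $\Oo_x=x_*\Oo_S$. The families of length one are the sheaves $x_*L$, where $L$ is a line bundle on $S$. For a sheaf $G$ on $X_S$ we denote the derived pull-back $Lx^*G$ by $G|_x$.

\begin{lemma} Let $S$ be a quasi-projective perfect variety, $N\in Q_n(S)$ and $x:S\to C$.

(a) The sheaf $\Oo_x$ is locally resolved by the Koszul complex of two functions. The determinant $\omega$ of the conormal sheaf of the graph is a line bundle pulled back from $C$.

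(b) The complex $N|_x$ commutes with base change. It is represented by a map of vector bundles $V_1\to V_0$ with $rk\,V_0-rk\,V_1=r$.

(c) The subsheaves $N'\subset N$ with $N/N'\simeq x_*L$ correspond to the line bundle quotients $L$ of $Coker(V_1\to V_0)$. The subsheaves $N'$ of $E_S$ containing $N$ with $N'/N\simeq x_*L$ correspond to the line subbundles $L\otimes\omega\subset V_1$ which map to zero in $V_0$. The same holds after any base change.
\end{lemma}
{\it Proof.} (a) Let $s$ be a closed point and $u,v$ regular parameters of $X$ at $x(s)$. The map $(u,v)$ to $\A^2_W$ is unramified at this point. Hence $X$ is locally a hypersurface $\{F=0\}$ in a scheme $P$ \'etale over $\A^2_W$. Put $a=x^*u$ and $b=x^*v$. The Teichm\"uller point $([a],[b])$ lifts to a section $\sigma$ of $P_S$ which extends $x$, and $\sigma$ is locally cut out by the regular sequence $u-[a]$, $v-[b]$. We have $\sigma^*F=pw$. Here $w$ is a unit near $s$, because $u,v$ generate the maximal ideal of $x(s)$. So $u-[a],v-[b],F$ is a regular sequence with quotient $\Oo_x$. As $F$ is not a zero divisor on $P_S$, the Koszul complex of the first two functions on $X_S$ resolves $\Oo_x$. The construction commutes with base change, so $\omega$ comes from $C$.

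(b) Put $M=E_S/N$. Locally on $S$, its support and the image of $x$ lie in some $Spec\,B$. Write $B$ as a quotient of $W[T]=W[T_1,\ldots,T_e]$. The module $M$ is perfect over $W(A)$, hence over $W(A)[T]$: use the Koszul complex of the operators $T_i\otimes1-1\otimes T_i$ on $M[T]$. The ring $B\otimes W(A)$ is also perfect over $W(A)[T]$, since $W[T]$ is regular and $W(A)$ is flat over $W$. If an algebra is pseudo-coherent as a module over a ring, then pseudo-coherence over the algebra and over the ring are equivalent ([SP], More on Algebra, Pseudo-coherent modules). Hence $M$ is pseudo-coherent over $B\otimes W(A)$.

It follows that $M|_x$ and $N|_x$ are pseudo-coherent, and they commute with base change by Lemma 1.1(b). For a closed point $s$ the sheaf $N_s$ is torsion-free of rank $r$ on a regular surface, so its projective dimension is at most one. Thus $N|_x$ is perfect, of rank $r$ and Tor-amplitude $[-1,0]$. It has a global presentation because $S$ carries an ample line bundle (cf. [TT, 2.3.1]).

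(c) The first statement holds because the cokernel is $x^*N$. For the second, (a) gives isomorphisms compatible with base change:
$$
{\cal H}om(\Oo_x,M)\otimes\omega\simeq{\cal T}or_2(M,\Oo_x)\simeq Ker(V_1\to V_0).
$$
So the subbundles in question are the maps $x_*L\to M$ which are non-zero in every fiber. The cokernel of such a map is a family of length $n-1$, and the map is injective by Lemma 1.1(d). $\Box$

\bigskip

Let $F_n$ be the functor of flags $E_S=N_0\supset N_1\supset\ldots\supset N_n$ with $N_i\in Q_i(S)$. We always write $N_{i-1}/N_i=(x_i)_*L_i$. We use $\PP(\cdot)$ for the perfect scheme of line bundle quotients.

\begin{theorem} The functors $Q_n$ and $F_n$ are represented by projective perfect varieties, and $F_n\to Q_n$ is surjective.
\end{theorem}
{\it Proof.} By Lemma 1.2, $F_{n+1}=\PP(x^*N_n)$ is closed in a projective bundle over $F_n\times C$. Hence all $F_n$ are projective. Surjectivity on geometric points is the existence of composition series.

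By [BS, Theorem 1.1], the lattices between $p^nW^g$ and $W^g$ form a projective perfect variety. In view of Lemma 1.1, so do the length $n$ quotients of any finite free $W$-module $H$. Call this variety $Gr(H)$.

\medskip

{\it Step 1.} The quotients supported in an affine open $U\subset X$ form an open subfunctor $Q_n(U)$. Write $\Oo(U)$ as a quotient of $W[T]$ and $E(U)$ as a quotient of $H=W[T]^g$. Let $H_j\subset H$ be the part of degree at most $j$. The images of the $H_j$ in a quotient of length $n$ increase strictly until they fill it. Hence $H_{n-1}$ maps onto it.

Therefore $Q_n(U)$ is the locus of those $M\in Gr(H_n)$ for which

(i) $H_{n-1}\to M$ is onto;

(ii) each $T_i$ sends the kernel of this map to the kernel of $H_n\to M$;

(iii) the induced operators on $M$ commute, and the resulting map $H\to M$ factors through $E(U)$.

\noindent The first condition is open and the other two are closed by Lemma 1.1. So $Q_n(U)$ is a perfect variety. Any two points of $Q_n$ lie in a common $Q_n(U)$, hence $Q_n$ is a separated perfect scheme. Being the image of $F_n$, it is a proper perfect variety.

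\medskip

{\it Step 2.} Let $\Oo(1)$ be very ample and $E(j)$ globally generated. By the same argument with increasing images, $H'=H^0(X,E(j+2n))$ maps onto the twist of every quotient of length at most $2n$. This gives a morphism $Q_n\to Gr(H')$. If two geometric points $N,N'$ have the same image, then $E/(N\cap N')$ has length $n$, so $N=N'$. Thus the morphism is finite on models, and $Q_n$ is projective. $\Box$

\section{Quot to Chow.}

The morphism $\sum x_i:F_n\to Sym^n(C)$ is constant on the geometric fibers of $F_n\to Q_n$. Since the $h$-topology on perfect schemes is subcanonical (cf. [BS, Theorem 1.2 and \S4]), it descends to a morphism
$$
\pi:Q_n\to Sym^n(C).
$$
For a closed point $x$ with maximal ideal $\m_x$, put $Q_n(x)=\pi^{-1}(nx)$. By Lemma 1.1(c), the universal quotient over $\pi^{-1}(\sum n_ix_i)$ is killed by $\prod\m_{x_i}^{n_i}$. This gives the following description of the fibers.

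\begin{prop} The variety $Q_n(x)$ depends only on $r$ and on the $W$-algebra $\Oo_{X,x}/\m_x^n$. For distinct points $x_i$ one has $\pi^{-1}(\sum n_ix_i)\simeq\prod Q_{n_i}(x_i)$. \hfill$\Box$
\end{prop}

\begin{theorem} For every closed point $x$ and every $n\ge1$, the variety $Q_n(x)$ is irreducible of dimension $rn-1$.
\end{theorem}
The proof is given in the Appendix.

\bigskip

{\bf Remarks.}

(1) The completion of a two-dimensional regular local ring with residue field $k$ has the form $W[[u,v]]/(p-h)$ with $h\in(u,v)$. Modulo $(u,v)^n$ we may replace $h$ by a polynomial which is not divisible by $p$. By resolution of singularities [Li], the resulting ring occurs on some $X$. So the theorem applies to all these rings.

(2) For $W[[T]]$, the quotients which are cyclic over $W$ form a non-empty open set. Hence every $W[[T]]$-module of finite length is a limit of modules $W[[T]]/(p^n,T-a)$.

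\bigskip

As in [Ba, Proposition 4.5], irreducibility of the fibers determines the components of the total space.

\begin{corr} The variety $Q_n$ has pure dimension $rn$. Its irreducible components correspond to the collections $\mu=(\mu^D)$ of partitions of total size $n$, where $D$ runs over the irreducible components of $C$.
\end{corr}
{\it Proof.} Let $\mu$ have $l$ parts altogether. Let $B_\mu$ be the variety of tuples of pairwise distinct points $x_j^D\in D$, one for each part. It is irreducible of dimension $l$, and it maps to $Sym^n(C)$ by $\sum\mu_j^Dx_j^D$. The pull-back of $\pi$ to $B_\mu$ is proper, with irreducible fibers of dimension $rn-l$. Hence its total space is irreducible of dimension $rn$. These spaces map to $Q_n$ with finite fibers and cover it. Their images have different closures, since this is already so in $Sym^n(C)$. $\Box$

\section{Stratifications and Betti numbers.}

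For an integer $d\ge0$ define $m(d)$ and $j(d)$ by
$$
d=r\,m(d)-1-j(d),\qquad 0\le j(d)\le r-1 .
$$
Let $\Pi_n$ be the set of sequences $\dd=(d_1\ge\ldots\ge d_l\ge0)$ with $\sum m(d_a)=n$, and put $|\dd|=\sum d_a$. For $r=1$ this is a way of writing the partitions of $n$.

We call a perfect variety $S$ a {\it cell} if $S\times\A^a\simeq\A^b$ for some $a,b$. The next statement is a geometric form of the count of ideals by successive colon ideals (cf. [Lu], [Se], [Ly]).

\begin{prop} The variety $Q_n(x)$ has a filtration by closed subsets whose successive differences are $\#\Pi_n$ cells.
\end{prop}
{\it Proof.} Let $R=\widehat\Oo_{X,x}$, with regular parameters $u,v$. Let $R_A$ be the $\m_x$-adic completion of $R\otimes_WW(A)$. Its associated graded ring is $A[u,v]$. So $v$ is not a zero divisor, and every element of $O_A=R_A/v$ is uniquely a series $\sum[\alpha_j]u^j$. We view an $A$-point of $Q_n(x)$ as a quotient $M=R_A^r/N$, and denote the standard basis by $e_1,\ldots,e_r$.

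\medskip

{\it Step 1.} Let $M^{i,c}\subset M$ be generated by $v^{i+1}M$ and $v^ie_1,\ldots,v^ie_c$. At a point of $Q_n(x)$, let $a_{i,c}$ be the length of $M^{i,c}/M^{i,c-1}$, where $i\ge0$ and $1\le c\le r$. Then $a_{i,c}\ge a_{i+1,c}$ and
$$
\sum_{i,c}(i+1)(a_{i,c}-a_{i+1,c})=n .
$$
There are $r$ values of $d$ with $m(d)=i+1$, so the number of such arrays $a$ is $\#\Pi_n$. The lengths of the $M/M^{i,c}$ are upper semicontinuous. Hence the loci $S_a$ with a given array are the successive differences of a closed filtration. It remains to show that each $S_a$ is a cell.

\medskip

{\it Step 2.} For an $A$-point of $S_a$, all the $M^{i,c}$ are families. The module $M^{i,c}/M^{i,c-1}$ is cyclic over $O_A$ and is a family of length $a_{i,c}$, so it equals $O_A/u^{a_{i,c}}$. Therefore the kernel $\Lambda_i$ of $O_A^r\to v^iM/v^{i+1}M$ is freely generated by the columns of an upper triangular matrix with diagonal entries $u^{a_{i,c}}$.

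Put $N'=\{e\ |\ ve\in N\}$ and $M'=R_A^r/N'\simeq vM$. Then $N\mapsto N'$ is a morphism $S_a\to S_{a'}$, where $a'_{i,c}=a_{i+1,c}$. The images of $N$ and $N'$ in $O_A^r$ are $\Lambda_0$ and $\Lambda_1$. By induction on $n$, the variety $S_{a'}$ is a cell; in particular it is affine.

Fix a triangular basis of $\Lambda_1$ over $S_{a'}$. In this basis a sublattice $\Lambda_0$ of the required type has a unique Hermite normal form. It is upper triangular with diagonal $u^{b_c}$, $b_c=a_{0,c}-a_{1,c}$, and the other entries of row $c$ are arbitrary sums $\sum_{j<b_c}[\alpha_j]u^j$. So the pairs $(N',\Lambda_0)$ form a product $S'$ of $S_{a'}$ with an affine space.

\medskip

{\it Step 3.} Over $S'$, lift the basis of $\Lambda_0$ to elements $g_1,\ldots,g_r\in N'$. The points of $S_a$ over $(N',\Lambda_0)$ are the submodules $N\subset N'$ with image $\Lambda_0$ and with $N\cap vR_A^r=vN'$. Each of them has the form
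$$
N=vN'+\sum_cR_A\,(g_c+vw_c)
$$
for unique elements $w_c\in M'$ with $vw_c=0$. Conversely, any such $w_c$ give a submodule with these properties, because the $g_c$ are linearly independent modulo $v$. Thus $S_a$ is the $r$-th fiber power over $S'$ of the functor ${\cal T}$ of elements of $Ker(v:M'\to vM')$.

Every element of $M'$ is uniquely a combination, with Teichm\"uller coefficients, of the monomials $v^iu^je_c$ with $j<a'_{i,c}$. The same holds for $vM'$ and the monomials with $i\ge1$. So the functors of elements of $M'$ and $vM'$ are products of $S'$ with affine spaces. Dividing each monomial by $v$ gives a (non-additive) section of $M'\to vM'$. Hence ${\cal T}\times\A^e\simeq S'\times\A^{e'}$ over $S'$ for some $e,e'$, and $S_a$ is a cell. $\Box$

\bigskip

The Chow group and the Borel--Moore homology of a cell are one-dimensional, spanned by the fundamental class. A product of cells is a cell. So the usual induction (cf. [Fu, Example 19.1.11]) gives

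\begin{corr} Let $\xi=\sum n_ix_i$ with distinct $x_i$. The cycle map $A_*(\pi^{-1}(\xi))\otimes\Ql\to H_*(\pi^{-1}(\xi))$ is an isomorphism of vector spaces of dimension $\prod\#\Pi_{n_i}$. \hfill$\Box$
\end{corr}

For $\dd=(d_1,\ldots,d_l)\in\Pi_n$ let $G_\dd$ be the group of permutations which fix $\dd$. Let $\nu_\dd:C^l/G_\dd\to Sym^n(C)$ be the finite map $y\mapsto\sum m(d_a)y_a$.

\begin{theorem} There is an isomorphism in the derived category of $Sym^n(C)$:
$$
R\pi_*\Ql\simeq\bigoplus_{\dd\in\Pi_n}(\nu_\dd)_*\Ql\,[-2|\dd|].
$$
\end{theorem}

The morphism is constructed in Section 4, and the proof is completed in Section 6. Put $P_t(S)=\sum t^i\dim H^i(S)$, and let $b_i$ be the Betti numbers of $C$. By proper base change they are also those of $X$.

\begin{corr} One has
$$
\sum_{n\ge0}q^nP_t(Q_n)=\prod_{m\ge1}\ \prod_{d=r(m-1)}^{rm-1}
\frac{(1+t^{2d+1}q^m)^{b_1}}{(1-t^{2d}q^m)^{b_0}(1-t^{2d+2}q^m)^{b_2}} .
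$$
\end{corr}
{\it Proof.} By the theorem, $\bigoplus_nH^*(Q_n)$ is the graded symmetric algebra on $\bigoplus_{d\ge0}H^*(C)[-2d]$ as a bigraded vector space. The summand with index $d$ has $q$-degree $m(d)$. $\Box$

\bigskip

{\bf Example.} Let $X=\PP^1_W$, $E=\Oo$ and $n=2$. One component of $Q_2$ is the plane $Sym^2(\PP^1)$ of ideals containing $p$. The other is a $\PP^1$-bundle over $\PP^1$ with general point $(p^2,T-a)$. They meet along the discriminant conic. This gives $P_t(Q_2)=1+2t^2+2t^4$, in agreement with the formula.

\section{Towers of correspondences.}

Let $V_1\to V_0$ be a map of vector bundles on a projective perfect variety $S$. Put $K=[V_0]-[V_1]$ and $\rho=rk\,K$. Let $f:Z\to S$ be the projectivization of the cokernel, and $\zeta=c_1(\Oo(1))$. The variety $Z$ is the zero set of a section of $V_1^*(1)$ on $\PP(V_0)$. Pulling back to $\PP(V_0)$ and applying the localized top Chern class [Fu, 14.1], we get a map $f^!:A_i(S)\to A_{i+\rho-1}(Z)$. The formula for Segre classes gives
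\begin{equation}\label{push}
f_*(\zeta^j\cap f^!\alpha)=h_{j-\rho+1}(K)\cap\alpha,\qquad\mbox{where }\ \sum_ih_i(K)=c(K^*)^{-1}.
\end{equation}
In the same way, the Thom class and integration along $\PP(V_0)$ give a morphism $Rf_*\Ql\to\Ql[2-2\rho]$. Both constructions commute with base change. Under the cycle map, $f^!$ is the transpose of the induced map on cohomology (cf. [Fu, Chapter 19], [La]).

\bigskip

{\bf Definition.} (cf. [Ne]) Let $N\in Q_n(S)$, $x:S\to C$ and $m\ge1$. Denote by $Z_m^-$ and $Z_m^+$ the varieties over $S$ which parametrize chains
$$
N=N^0\supset N^1\supset\ldots\supset N^m,\qquad\mbox{resp.}\qquad N=N^0\subset N^1\subset\ldots\subset N^m\subset E,
$$
whose successive quotients are $x_*L^1,\ldots,x_*L^m$ for some line bundles $L^i$.

\bigskip

By Lemma 1.2, each of these is a tower of $m$ maps of the above kind. At the $i$-th step, represent $N^{i-1}|_x$ by $V_1\to V_0$ and proceed as follows.

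In $Z_m^-$ we use $V_1\to V_0$ for $i=1$, and $V_1/(L^{i-1}\otimes\omega)\to V_0$ for $i\ge2$. Here $\Oo(1)=L^i$.

In $Z_m^+$ we use $V_0^*\to V_1^*$ for $i=1$, and $V_0^*/(L^{i-1})^*\to V_1^*$ for $i\ge2$. Here $\Oo(1)=(L^i\otimes\omega)^*$.

\noindent The subbundles by which we divide are provided by Lemma 1.2(c), and the division does not change the cokernel. Let $\zeta_i$ be the class $\zeta$ of the $i$-th step. Composing the steps, we obtain maps
$$
f^!:A_i(S)\to A_{i+rm-1}(Z^-_m),\qquad f^!:A_i(S)\to A_{i-rm-1}(Z^+_m).
$$

Let $D$ be a component of $C$ with normalization $\widetilde D$, and let $[\widetilde D]$ be the fundamental class of this smooth curve before perfection. Take $S=Q_n\times\widetilde D$. The last term of the chain defines maps $g:Z_m^\pm\to Q_{n\mp m}$, and we put
$$
P^D_{\pm m}(\alpha)=g_*f^!(\alpha\times[\widetilde D]).
$$
These operators preserve the space ${\mathbb F}=\bigoplus_nA_{rn}(Q_n)$, which is spanned by the irreducible components. Recall that the intersection form on vertical divisors is $D\cdot D'=\deg\Oo_X(D)|_{D'}$.

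\begin{theorem} The operators $P^D_i$ on ${\mathbb F}$ do not depend on the presentations chosen, and
$$
[P^D_i,P^{D'}_j]=(-1)^{ri-1}\,ri\;\delta_{i+j,0}\,(D\cdot D')\;Id .
$$
The monomials in the $P^D_{-m}$, $m>0$, applied to the class of the point $Q_0$ form a basis of ${\mathbb F}$.
\end{theorem}

The constant is the one found in [Ba] for stable sheaves on a complex surface. The theorem is proved in Section 6.

\bigskip

{\it Beginning of the proof of Theorem 3.3:} Let $\dd\in\Pi_n$ have $l$ terms. Over $C^l$, start with $N=E$ and form the tower $Z^-_{m(d_1)}$ at the first point. Over the result form $Z^-_{m(d_2)}$ at the second point, and so on. We get $f:Z_\dd\to C^l$ and $g:Z_\dd\to Q_n$. Let $\zeta_{a,i}$ be the classes of the $a$-th tower, and put $\theta=\prod_a\zeta_{a,1}^{j(d_a)}$. Now pull back by $g$, multiply by $\theta$, integrate along $f$ and average over $G_\dd$. This defines a morphism
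$$
R\pi_*\Ql\to(\nu_\dd)_*\Ql[-2|\dd|].
$$

As in [dCM], it is enough to check that the sum of these morphisms is bijective on the stalks at closed points $\xi$. The stalk of the target has a basis indexed by the unordered collections $\lambda=\{(d_a,y_a)\}$ with $\sum m(d_a)y_a=\xi$. The corresponding component of our map is evaluation on a class $z_\lambda\in A_{|\dd|}(\pi^{-1}(\xi))$. This class is the average of $g_*(\theta\cap f^![y])$ over the points $y\in C^l$ which represent $\lambda$. By Corollary 3.2, the number of collections equals $\dim H^*(\pi^{-1}(\xi))$. By the same corollary, it remains to prove that the $z_\lambda$ are linearly independent in $A_*(\pi^{-1}(\xi))$.

\section{A descent result.}

For two polynomials $c,c'$ in Chern classes on a projective perfect variety, we write $c\equiv c'$ if $\deg(c\cap\alpha)=\deg(c'\cap\alpha)$ for all cycles $\alpha$. This relation is preserved by products and pull-backs. It can be checked after a proper surjective base change.

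Let $Y\subset C$ be a closed subset. Denote by $Q_n^Y$ and $F_n^Y$ the loci of quotients and flags supported on $Y$. Let $\gamma$ be a locally constant function on $Y$ or the first Chern class of a line bundle on $Y$. On $F_n^Y$ put
$$
z_i=c_1(L_i),\qquad\tau_j(\gamma)=\sum_{i=1}^nz_i^j\,x_i^*\gamma .
$$

\begin{prop} (a) The two pull-backs of $\tau_j(\gamma)$ to $F^Y_n\times_{Q^Y_n}F^Y_n$ are equivalent under $\equiv$.

(b) Let $\Phi$ be a polynomial in the classes $\tau_j(\gamma)$. Every $\alpha\in A_*(Q_n^Y)$ is the image of some $\tilde\alpha\in A_*(F_n^Y)$, and the number $\langle\Phi,\alpha\rangle=\deg(\Phi\cap\tilde\alpha)$ does not depend on $\tilde\alpha$.
\end{prop}
{\it Proof.} For a proper surjection $F\to Q$, the sequence of rational Chow groups
$$
A_*(F\times_QF)\to A_*(F)\to A_*(Q)\to0
$$
is exact, the first map being the difference of the two direct images [Ki, Theorem 1.8]. So (b) follows from (a).

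To prove (a), consider two flags $N_\bullet$, $N'_\bullet$ with $N_n=N'_n$ over an irreducible projective base $V$. Any two composition series of a module are joined by a sequence of series in which neighbors differ in exactly one term; this is the usual proof of the Jordan--H\"older theorem. Choose such a sequence at a geometric generic point of $V$, and replace $V$ by the closure of that point in $V\times F_n^Y\times\ldots\times F_n^Y$. We may then assume that the flags agree except for one term, and that $N_i\ne N'_i$ at the generic point. We mark the data of the second flag with primes.

The two maps
$$
N_i/N_{i+1}\to N_{i-1}/N_i',\qquad N_i'/N_{i+1}\to N_{i-1}/N_i
$$
are generically isomorphisms. Hence $x_{i+1}=x_i'$ and $x'_{i+1}=x_i$, and we get injections of line bundles $L_{i+1}\to L'_i$ and $L'_{i+1}\to L_i$. Both have the cokernel $N_{i-1}/(N_i+N'_i)$. So they vanish along the same Cartier divisor $\Delta$, and on the support of $\Delta$ we have $x_i=x_i'$ and $L_i\simeq L_i'$.

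With $e=c_1(\Oo(\Delta))$ we get $z_{i+1}=z_i'-e$ and $z'_{i+1}=z_i-e$. Define a polynomial $\psi$ by $z^j-(z-e)^j=e\,\psi(z,e)$. Then
$$
\tau'_j(\gamma)-\tau_j(\gamma)=e\cdot\big(\psi(z_i',e)\,x_i'^*\gamma-\psi(z_i,e)\,x_i^*\gamma\big).
$$
The second factor vanishes on the support of $\Delta$, and $e\cap\alpha$ is always represented by a cycle on this support. $\Box$

\section{Computation of the tautological numbers.}

Fix a component $D$ of $C$ and put $\gamma_D=c_1(\Oo_X(D)|_C)$. In this section $S$ is projective, $x:S\to C$ factors through $\widetilde D$, and $\eta$ is the pull-back to $S$ of the class of a point of $\widetilde D$. Thus $\eta^2=0$, and $c_1(\omega)$ is equivalent to a multiple of $\eta$. If $x$ is constant then $\eta=0$.

\begin{lemma} For any $x':S\to C$ and any line bundle $L$ on $S$,
$$
ch\big((x'_*L)|_x\big)\equiv ch(L)\cdot x'^*\gamma_D\cdot\eta .
$$
\end{lemma}
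{\it Proof.} Teichm\"uller lifts of transition functions extend $L$ to $W(S)$, so we may assume that $L$ is trivial. It is then enough to treat $S=\widetilde D\times\widetilde D'$, where $D'$ is a component of $C$. Put $\delta=\Oo_{x'}|_x$.

On a suitable smooth model, $\delta$ is generically acyclic and is locally the Koszul complex of two functions. Over a discrete valuation ring such a complex has $H_0\simeq H_1$ and $H_2=0$. Hence $rk\,\delta=0$ and $c_1(\delta)=0$. It remains to show that $ch_2(\delta)$ has degree $D\cdot D'$ on $[\widetilde D]\times[\widetilde D']$.

For the rest of the proof $D$, $\widetilde D$ and $\widetilde D'$ are not perfected, and $S'$ is the perfection of $\widetilde D'$. Let ${\cal K}$ be the derived restriction of $\Oo_{x'}$ to the Cartier divisor $D\times S'\subset X_{S'}$. It descends to a perfect complex ${\cal K}_0$ on $D\times S_0$, where $S_0\to\widetilde D'$ is an iterated Frobenius map of large degree $p^e$. The pull-back ${\cal K}_1$ of ${\cal K}_0$ to $\widetilde D\times S_0$ is a model of $\delta$. By Riemann--Roch, the required degree is $p^{-e}\chi({\cal K}_1)$.

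The structure sheaves of $\widetilde D$ and $D$ differ by skyscrapers, and ${\cal K}_0$ has rank and degree zero on each curve $\{y\}\times S_0$. Hence $\chi({\cal K}_1)=\chi({\cal K}_0)$. The direct image of ${\cal K}$ on $S'$ has the same cohomology sheaves as the complex $x'^*\Oo_X(-D)\to\Oo_{S'}$. So the direct image of ${\cal K}_0$ on $S_0$ has rank zero and degree $p^e(D\cdot D')$, and this number is $\chi({\cal K}_0)$. $\Box$

\bigskip

Now let $N$ be the last term of a flag $S\to F_n$, and form the towers $Z_m^\pm$ over $S$. By the lemma, a modification at $x$ does not change $ch(N|_x)$ up to $\equiv$. So for every sheaf $N^i$ of either tower
\begin{equation}\label{ch}
ch(N^i|_x)\equiv r+\eta\Big(\deg E|_D-\sum_{j\ge0}\frac{\tau_j(\gamma_D)}{j!}\Big).
\end{equation}
For a class $\Psi$ on a tower, write $f_*\Psi\equiv\Psi'$ if $\deg(\Psi\cap f^!\alpha)=\deg(\Psi'\cap\alpha)$ for all $\alpha\in A_*(S)$. This operation is linear over the classes pulled back from $S$.

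\begin{lemma} Let $\Psi$ be a homogeneous polynomial in $\zeta_1,\ldots,\zeta_m$.

(a) On $Z_m^-$, up to a multiple of $\eta$, the class $f_*\Psi$ is equivalent to a number $\int\Psi$. This number vanishes unless $\deg\Psi=rm-1$. If $m(d)=m$, then
$$
\int\zeta_1^{j(d)}(\zeta_1^d+\ldots+\zeta_m^d)=1 .
$$

(b) On $Z_m^+$ one has $f_*(\eta\Psi)\equiv0$ and $f_*(1)\equiv(-1)^{rm-1}\,rm\;\eta\,\tau_{rm-1}(\gamma_D)$.
\end{lemma}
{\it Proof.} (a) We work modulo $\eta$. By (\ref{ch}), the class $K$ of the first step is equivalent to a trivial bundle of rank $r$. The class of the $i$-th step, $i\ge2$, is equivalent to the sum of this bundle and $L^{i-1}$. By (\ref{push}), the steps act as follows:
$$
\zeta_i^j\mapsto\zeta_{i-1}^{j-r}\quad(i\ge2,\mbox{ with value }0\mbox{ if }j<r),\qquad\zeta_1^j\mapsto\delta_{j,r-1}.
$$
This proves the first two claims. In the last formula the terms without $\zeta_m$ give zero. The term $\zeta_1^{j(d)}\zeta_m^d$ goes to $\zeta_1^{r-1}$ and then to $1$.

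(b) In the same way, the $i$-th step with $i\ge2$ sends $\zeta_i^j$ to $\zeta_{i-1}^{j+r}$ modulo $\eta$. The first step has $K=-[N|_x]^*$, so it sends $\zeta_1^j$ to $c_{j+r+1}(N|_x)$. This class is a multiple of $\eta$. Hence all terms divisible by $\eta$ disappear at the first step, and $f_*(1)\equiv c_{rm+1}(N|_x)$. Since $\eta^2=0$, Newton's formulas and (\ref{ch}) give
$$
c_j(N|_x)\equiv(-1)^{j-1}(j-1)!\;ch_j(N|_x)\equiv(-1)^j(j-1)\,\eta\,\tau_{j-2}(\gamma_D)
$$
for $j\ge2$. Take $j=rm+1$. $\Box$

\bigskip

{\it End of the proof of Theorem 3.3:} We use the triangularity argument familiar from the theory of Chern numbers. Let $Y$ be the support of $\xi$, and let $1_y$ be the characteristic function of $y\in Y$. For a collection $\mu=\{(d_b',y_b')\}$ over $\xi$ put
$$
\Phi_\mu=\prod_{b:\ d_b'>0}\tau_{d_b'}(1_{y_b'}).
$$
Let $\lambda=\{(d_a,y_a)\}$ be another collection over $\xi$. On the fiber of $Z_\dd$ over $y$ we have $\tau_d(1_{y'})=\sum_{a:\,y_a=y'}\sum_i\zeta_{a,i}^d$. Expand $\Phi_\mu$ and apply Lemma 6.2(a), with $\eta=0$, to the towers one at a time, starting from the last.

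This expresses $\langle\Phi_\mu,z_\lambda\rangle$ as a sum over the maps $b\mapsto a$ with $y_a=y_b'$, defined on the positive entries of $\mu$. A term vanishes unless each $d_a$ is the sum of the $d_b'$ assigned to it. So the pairing is zero if $\mu$ has fewer positive entries than $\lambda$. Suppose that they have equally many. Then only bijections between equal positive entries contribute, and each contributes $1$. Such a bijection exists exactly when $\mu=\lambda$, because $\xi$ and the positive entries determine the zero entries.

Thus the matrix $\langle\Phi_\mu,z_\lambda\rangle$ is triangular with non-zero diagonal, and the $z_\lambda$ are linearly independent. $\Box$

\bigskip

{\it Proof of Theorem 4.1:} Take $Y=C$. Let $\eta_D$ be the class of a smooth point of $C$ lying on $D$, so that $\gamma_D\equiv\sum_{D'}(D\cdot D')\eta_{D'}$. Let $\Lambda$ be the polynomial ring over ${\mathbb Q}$ in variables $T_{m,D}$ of weight $m\ge1$. Substituting $T_{m,D}=\tau_{rm-1}(\eta_D)$, we get from Proposition 5.1 a pairing between the weight $n$ part of $\Lambda$ and $A_{rn}(Q_n)$. We claim that
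\begin{align}
\langle\Phi,P^D_{-m}\alpha\rangle&=\langle\partial\Phi/\partial T_{m,D},\ \alpha\rangle,\label{cre}\\
\langle\Phi,P^D_m\alpha\rangle&=(-1)^{rm-1}\,rm\sum_{D'}(D\cdot D')\,\langle T_{m,D'}\Phi,\ \alpha\rangle.\label{ann}
\end{align}
Since $f^!$ commutes with proper direct images, we may lift $\alpha\in A_{rn}(Q_n)$ to a class $\tilde\alpha$ on $F_n$ and work over $S=F_n\times\widetilde D$.

On $Z_m^-$ the chain extends the flag of $N$ to a flag of $N^m$. For the longer flag, $\Phi$ takes the value
$$
\Phi+\eta\sum_{m'}\frac{\partial\Phi}{\partial T_{m',D}}\,\big(\zeta_1^{rm'-1}+\ldots+\zeta_m^{rm'-1}\big).
$$
The first term is pulled back from $F_n$ and its degree $r(n+m)$ exceeds the dimension of $\tilde\alpha$, so it contributes nothing. Lemma 6.2(a) applied to the second term gives (\ref{cre}).

On $Z_m^+$ we first pass to the proper surjective cover $Z_m^+\times_{Q_{n-m}}F_{n-m}$. There $N$ has two flags: the given one, and the flag of $N^m$ followed by the chain. By Proposition 5.1(a), the value of $\Phi$ for the flag of $N^m$ is equivalent to its value for the given flag of $N$, up to $\eta$ times a polynomial in the $\zeta_i$ with coefficients from $F_n$. Now Lemma 6.2(b) gives (\ref{ann}).

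By (\ref{cre}), the vectors $P^{D_1}_{-m_1}\cdots P^{D_l}_{-m_l}[Q_0]$ are dual to the monomials of $\Lambda$, up to positive factors. By Corollary 2.3, the number of monomials of weight $n$ is $\dim A_{rn}(Q_n)$. Hence these vectors form a basis, and the pairing identifies ${\mathbb F}$ with the graded dual of $\Lambda$. So (\ref{cre}) and (\ref{ann}) determine the operators, and the relations follow from those between differentiations and multiplications in $\Lambda$. $\Box$

\section{Appendix: irreducibility of the fibers.}

Here we prove Theorem 2.2, using only Section 1 and Proposition 2.1. Put $R=\widehat\Oo_{X,x}$, with maximal ideal $\m$, and identify $E$ with $R^r$.

The {\it type} of a module $M$ of finite length is the sequence $\sss=(s_1,s_2,\ldots)$, where $s_i$ is the length of $(0:_M\m^i)/(0:_M\m^{i-1})$. It is the Hilbert function of the Matlis dual of $M$. Put $s_0=0$ and
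$$
\varepsilon(\sss)=\frac12\sum_{i\ge0}(s_i-s_{i+1})^2 .
$$
A recursion similar to the following one is used over a field in [BCJ].

\begin{lemma} The quotients of type $\sss$, if there are any, form the image of an injective morphism $Q_\sss\to Q_n(x)$, where $Q_\sss$ is irreducible of dimension $rn-\varepsilon(\sss)$. Division by the socle defines an open map $Q_\sss\to Q_{(s_2,s_3,\ldots)}$.
\end{lemma}
{\it Proof.} By Lemma 1.2, $\dim N/\m N=r+\dim soc(E/N)$ at every point. Suppose that $Q_{(s_2,s_3,\ldots)}$ has been constructed, with universal submodule $N'$. Then $N'/\m N'$ is a vector bundle of rank $r+s_2$. The Grassmannian of its quotients of rank $s_1$ parametrizes the $N$ with $\m N'\subset N\subset N'$ and $\dim N'/N=s_1$. Let $Q_\sss$ be the locus where $N'/N$ is the whole socle of $E/N$. It is given by the open condition $\dim N/\m N\le r+s_1$. If it is not empty, its dimension is $\sum s_i(r+s_{i+1}-s_i)=rn-\varepsilon(\sss)$. $\Box$

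\bigskip

If $f\in\m\setminus\m^2$, then $R/((f)+\m^n)$ has type $(1^n)$. Let $\Omega_n\subset Q_n(x)$ be the closure of the locus of this type. It is irreducible of dimension $rn-1$, and we have to show that it is all of $Q_n(x)$. Call a module {\it nodal} if it is a quotient of $R/(uv)$ for some regular parameters $u,v$.

\begin{lemma} Every nodal quotient of $E$ of length $n$ lies in $\Omega_n$.
\end{lemma}

We postpone the proof of this lemma.

\bigskip

\noindent{\it Proof of Theorem 2.2:} We have $Q_1(x)=\PP^{r-1}$. Let $n\ge2$ and assume the theorem for $n-1$.

\medskip

{\it Step 1.} Let $I$ be the variety of pairs $N'\supset N$ in $Q_{n-1}(x)\times Q_n(x)$. By Lemma 1.2 it is cut out locally by $rk\,V_1$ equations in the bundle $\PP(V_0)$ over $Q_{n-1}(x)$. So each of its components has dimension at least
$$
\big(r(n-1)-1\big)+(r-1)=rn-2 .
$$
An irreducible component of $Q_n(x)$ is the closure of the image of some $Q_\sss$. This image contains a non-empty open subset of $Q_n(x)$, over which the fibers of $I$ are projective spaces of dimension $s_1-1$. Hence $rn-\varepsilon(\sss)+s_1-1\ge rn-2$, that is,
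$$
\varepsilon(\sss)\le s_1+1 .
$$
On the other hand, $2\varepsilon(\sss)\ge s_1^2+s_1$. So $s_1\le2$, and $\sss$ is one of
$$
(1^n),\qquad(1^a,2^b,1^c),\qquad(2^b,1^c),\qquad\mbox{with }a,b,c\ge1 .
$$
In the second case $\sss$ is the Hilbert function of a quotient ring of $R$. Such a function cannot take the value $2$ if it starts with $1,1$. Hence $a=1$.

\medskip

{\it Step 2.} We show that a general quotient of type $\sss=(1,2^b,1^c)$ is nodal. The cyclic quotients form an open subset of $Q_\sss$. They are Gorenstein rings $R/J$, so their Hilbert function is $\sss$. Over this open subset, therefore,
$$
Ker\big(Sym^2(\m/\m^2)\otimes M/\m M\to\m^2M/\m^3M\big)
$$
is a subbundle. The condition that it contains a product of two independent linear forms is open. Both conditions hold for $R/(uv,u^{b+1}-v^{b+c})$, so they hold on a dense open subset of $Q_\sss$.

At a closed point of that subset, $J$ contains an element $f\in u_2v_2+\m^3$, where $u_2,v_2$ are regular parameters. If $f-u_jv_j\in\m^{j+1}=u_j\m^j+v_j\m^j$, we can change $u_j$ and $v_j$ by elements of $\m^j$ so that the difference lies in $\m^{j+2}$. In the limit $f$ is a product of two regular parameters, as required.

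By the last statement of Lemma 7.1, a general quotient of type $(2^b,1^c)$ is obtained from a general one of type $(1,2^b,1^c)$ by dividing by the socle. So it is nodal too. By Lemma 7.2 both loci lie in $\Omega_n$. Hence $\Omega_n$ is the only component. $\Box$

\bigskip

\noindent{\it Proof of Lemma 7.2:} A surjection $E\to R/J$ lifts to a surjection $E\to R$. Pulling back ideals along it, we reduce to the case $r=1$. We may also assume $n\ge2$.

\medskip

{\it Step 1.} We describe the closed set $\Gamma\subset Q_n(x)$ of ideals which contain $uv$ (cf. [Ra] for a node over a field). The maximal ideal of $R/(uv)$ is $uO_1\oplus vO_2$, where $O_1=R/v$ and $O_2=R/u$ are discrete valuation rings. An ideal whose two projections are $u^iO_1$ and $v^jO_2$ contains $u^{i+1}O_1\oplus v^{j+1}O_2$. It follows that $\Gamma$ is the union of the irreducible curves
$$
\Gamma_i=\big\{(uv,\ u^{i+1},\ v^{n-i+1},\ [\alpha]u^i+[\beta]v^{n-i})\ \big|\ (\alpha:\beta)\in\PP^1\big\},\qquad1\le i\le n-1 .
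$$
Put $J_i=(uv,u^i,v^{n-i+1})$. The curve $\Gamma_i$ joins $J_i$ to $J_{i+1}$. Consecutive curves meet only at their common point $J_{i+1}$, and the other pairs are disjoint. Thus $\Gamma$ is a chain with ends $J_1=(u,v^n)$ and $J_n=(u^n,v)$.

\medskip

{\it Step 2.} For $(a,b)\in\A^2$ put
$$
f_{a,b}=uv+[a]u+[b]v .
$$
Away from the origin, $(f_{a,b})+\m^n$ is an ideal whose quotient has type $(1^n)$. This defines a morphism $\A^2\setminus0\to\Omega_n$. Let $G\subset\A^2\times\Omega_n$ be the closure of its graph, and $G_0\subset\Omega_n$ the fiber over the origin.

The condition $f_{a,b}\in J$ is closed by Lemma 1.1(c), so $G_0\subset\Gamma$. On suitable models, $G\to\A^2$ is a proper birational morphism to a smooth surface. Hence $G_0$ is connected by Zariski's connectedness theorem. On the punctured axis $b=0$ the element $f_{a,0}=u(v+[a])$ is a unit times $u$, so our morphism is constant there, with value $J_1$. On the other axis it has value $J_n$. Therefore $G_0$ contains both ends of the chain.

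If $G_0$ did not contain some $\Gamma_i$, it would meet $\Gamma_i$ in a finite set. Then $J_1$ and $J_n$ would lie in different connected components of $G_0$. So $G_0=\Gamma$, and $\Gamma\subset\Omega_n$. $\Box$

\end{document}
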